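\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Re{\mathop{\mathrm{Re}}\nolimits}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\cE{{\mathcal{E}}}
\def\cP{{\mathcal{P}}}
\def\cD{{\mathcal{D}}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}

\title[Time of validity of the cubic NLS for the Lieb--Liniger gas]{The time of validity of the defocusing cubic nonlinear Schr\"odinger equation for the Lieb--Liniger gas with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ bosons on the line with a repulsive delta interaction in the mean-field scaling, starting from a product state $u_0^{\otimes N}$. For every Schwartz function $u_0$ and every coupling constant, we prove that the fraction of particles outside the solution of the cubic nonlinear Schr\"odinger equation (NLS) is at most $C\<t\>^{1/2}/N$ at all times. The NLS thus describes the gas for $|t|\ll N^2$, far beyond the logarithmic times covered by earlier estimates. This order is optimal: the approximation fails on every interval $[t,3t]$ with $t\ge C_*N^2$. The proof is based on a many-body version of the modified energy that Kawamoto and Mizutani introduced to construct modified wave operators. We show an exact identity for this energy, and a lower bound in which the self-interaction of the particles costs only $t^{1/2}/N$. The Bethe ansatz is not used.
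\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction}

This paper concerns the long time dynamics of the Lieb--Liniger gas \cite{LL} in the mean-field scaling:
\begin{align}
\label{LL}
i\partial_t\Psi_N=H_N\Psi_N,\quad H_N=-\frac12\sum_{j=1}^N\partial_{x_j}^2+\frac{\lambda}{N-1}\sum_{i<j}\delta(x_i-x_j),\quad \Psi_N(0)=u_0^{\otimes N},
\end{align}
where $N\ge2$, $\lambda>0$ and $\|u_0\|_{L^2(\R)}=1$. The operator $H_N$ is defined by its closed quadratic form on $H^1(\R^N)$. For large $N$, the particles are expected to follow the defocusing cubic NLS
\begin{align}
\label{NLS}
i\partial_tu+\frac12\partial_x^2u=\lambda|u|^2u,\quad u(0)=u_0.
\end{align}
Let $\gamma_N^{(k)}(t)$ be the $k$-particle reduced density matrix of $\Psi_N(t)$, normalized to have trace one. The error of this approximation is measured by
$$
\alpha_N(t)=1-\<u(t),\gamma_N^{(1)}(t)u(t)\>\in[0,1],
$$
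the expected fraction of particles that are not in the state $u(t)$. The question we address is for how long $\alpha_N(t)$ remains small.

On bounded time intervals the limit $N\to\infty$ is well understood. Equation \eqref{NLS} was derived from shrinking pair potentials by Adami, Golse and Teta \cite{AGT} (see \cite{CH} for the focusing case), and from the delta interaction by Ammari and Breteaux \cite{AB}. The work closest to ours is that of Rosenzweig \cite{Ro}. He proved convergence for \eqref{LL} at the rate of a fractional power of $1/N$, with a constant that grows exponentially in time. Such a bound is effective for $|t|\lesssim\log N$.

Exponential growth in time is common to the general results on mean-field limits, such as \cite{RS,Pi,CLS}. It can be reduced, or even removed, when the solution of the limit equation disperses fast enough; see \cite{KP,GM,Lee,DL}. Equation \eqref{NLS} lies outside this short-range regime. Its solutions satisfy $\|u(t)\|_{L^\infty}^2\sim|t|^{-1}$, which is not integrable, and they carry a logarithmic phase correction for all time \cite{Oz,HN,DZ}.

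Physical considerations suggest an answer. The expanding gas has density of order $N/t$, so the dimensionless Lieb--Liniger parameter, the coupling divided by the density, is of order $t/N^2$. One expects mean-field behavior while this parameter is small, and a transition to a strongly correlated gas afterwards; see \cite{OS} for the physics of this transition and \cite{LSY} for the rigorous theory of ground states. To the best of our knowledge, neither half of this prediction has been established for the dynamics \eqref{LL}. We prove both.

Our starting point is the paper of Kawamoto and Mizutani \cite{KM1} on the final state problem for \eqref{NLS} with large scattering data. They linearize the equation around the asymptotic profile and turn the non-integrable potential into a positive term of a modified energy. For subsequent progress on the final state problem we refer to \cite{KM2,SW1,SW2}. Here their idea is applied to the quantum fluctuations around $u$.

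\subsection{Main result}

\begin{theorem}
\label{theorem_1}
Let $\lambda>0$ and $u_0\in\mathcal S(\R)$ with $\|u_0\|_{L^2}=1$. Then there exists $C=C(\lambda,u_0)$ such that, for all $N\ge2$ and $t\in\R$,
\begin{align}
\label{main}
\alpha_N(t)\le C\,\frac{\<t\>^{1/2}}{N}.
\end{align}
Consequently, for $1\le k\le N$,
\begin{align}
\label{main_trace}
\Tr\Big|\gamma_N^{(k)}(t)-|u(t)^{\otimes k}\>\<u(t)^{\otimes k}|\Big|\le2\Big(\frac{Ck}{N}\Big)^{1/2}\<t\>^{1/4}.
\end{align}
\end{theorem}

\begin{remark}$ $
\begin{itemize}
\item[(1)] If $T_N=o(N^2)$, then for each $k$ the mean-field limit holds in trace norm, uniformly for $|t|\le T_N$.
\item[(2)] There is no smallness assumption. Since the mass is normalized, large data correspond to large $\lambda$. The exponents in \eqref{main} do not depend on $\lambda$ or $u_0$.
\item[(3)] At fixed time, \eqref{main} gives $\alpha_N=O(1/N)$. This is the order known for more regular interactions \cite{KP,CLS}, and it improves the rate of \cite{Ro} for Schwartz data.
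\item[(4)] Complete integrability enters only through the theorem of Deift and Zhou \cite{DZ} on the solution of \eqref{NLS}, which is stated as Proposition \ref{prop_DZ} below.
\end{itemize}
\end{remark}

The second result shows that the time scale $N^2$ cannot be improved for any choice of the data. It also shows that the rescaled density is not affected by the breakdown.

\begin{theorem}
\label{theorem_2}
Under the assumptions of Theorem \ref{theorem_1}, there exist $c_*,C_*>0$, depending only on $\lambda$ and $u_0$, such that the following hold for all $N\ge2$.
\begin{itemize}
\item[(1)] For every $t\ge C_*N^2$, we have $\displaystyle\max_{t\le\tau\le3t}\alpha_N(\tau)\ge c_*$.
\item[(2)] For every $t\ge0$ and $\chi\in W^{1,\infty}(\R)$,
$$
\Big|\int_\R\chi\Big(\frac{x}{1+t}\Big)\big(\gamma_N^{(1)}(t;x,x)-|u(t,x)|^2\big)dx\Big|\le C_*N^{-1/3}\|\chi\|_{W^{1,\infty}}.
$$
\end{itemize}
\end{theorem}

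By (1), the power $1/2$ in \eqref{main} cannot be lowered. Since complex conjugation reverses time in both \eqref{LL} and \eqref{NLS}, we consider only positive times from now on.

\subsection{Idea of the proof}

We shift time by one and apply the pseudo-conformal transform: for $t\ge1$, define $v$ and $\Phi$ by
\begin{align}
\label{pseudo}
u(t-1,x)=t^{-\frac12}e^{\frac{ix^2}{2t}}v\Big(t,\frac xt\Big),\quad
\Psi_N(t-1,X)=t^{-\frac N2}e^{\frac{i|X|^2}{2t}}\Phi\Big(t,\frac Xt\Big).
\end{align}
With $T=-\partial_x^2$ and $\rho=|v|^2$, they solve
\begin{align}
\label{v}
i\partial_tv&=hv,& h&=\frac{T}{2t^2}+\frac{\lambda\rho}{t},\\
\label{Phi}
i\partial_t\Phi&=t^{-1}S\Phi,& S&=\frac1{2t}\sum_{j=1}^NT_j+\frac{\lambda}{N-1}\sum_{i<j}\delta(x_i-x_j),
\end{align}
and $\Phi(1)=v(1)^{\otimes N}$.

In our time variable, the modified energy of \cite{KM1} for a perturbation $\psi$ of $v$ consists, up to a time-dependent factor, of
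\begin{align}
\label{KM}
\frac{1}{2t}\|\psi'\|^2+2\lambda\|\Re(\overline v\psi)\|^2
\end{align}
and a weighted $L^2$-norm of $\psi$. The second term in \eqref{KM} is the quadratic part of $\frac\lambda2\||v+\psi|^2-\rho\|^2$. We use the latter expression, and replace $|v+\psi|^2$ by the empirical measure of the particles.

To do so, we single out the first particle and write $X=(x,Y)$ with $Y=(x_2,\dots,x_N)$. For fixed $Y$, we set
\begin{equation}
\label{decomposition}
\begin{gathered}
f=\Phi(t,\cdot,Y),\quad G=\<v,f\>,\quad\psi=f-Gv,\quad\sigma=|f|^2-\rho\|f\|^2,\\
\mu=\frac1{N-1}\sum_{j=2}^N\delta_{x_j},\quad\nu=\mu-\rho\,dx.
\end{gathered}
\end{equation}
Writing $\E$ for integration in $Y\in\R^{N-1}$, we define
\begin{align}
\label{energy}
\alpha=\E\|\psi\|^2,\quad\kappa=\E\|\psi'\|^2,\quad\cP=\E\int\sigma\,d\nu,\quad
\cE=\frac{\kappa}{2t}+\frac\lambda2\cP.
\end{align}
Then $\alpha(t)=\alpha_N(t-1)$, and all four quantities vanish at $t=1$.

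The first step is an exact formula for $d\cE/dt$ (Lemma \ref{lemma_identity}). As in \cite{KM1}, all terms with the non-integrable coefficient $t^{-1}$ cancel. What is left is a negative term, and errors with the coefficient $t^{-2}$.

The second step has no counterpart in \cite{KM1}. Formally $\cP$ is the square of the $L^2$-norm of $\nu$, but the infinite self-interaction has been removed, so $\cP$ has no sign. We smear the particles over intervals of length $r$ and obtain
$$
\cP\gtrsim\cD-C\Big(r^2\kappa+\frac1{Nr}\Big)-(\text{a small multiple of }\alpha),
$$
where $\cD\ge0$ controls $\nu$ at the scale $r$ (Lemma \ref{lemma_key}). The kinetic part of $\cE$ allows $r\sim t^{-1/2}$, and then $1/(Nr)\sim t^{1/2}/N$. This is the source of the rate in \eqref{main}. Intervals containing too many particles are treated separately, so no a priori bound for the density is needed. Finally, $d\alpha/dt\le\alpha/(4t)+C(\cD+\kappa/t)/t$, and a Gronwall argument for $\cE$ plus a small multiple of $\alpha$ completes the proof.

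For Theorem \ref{theorem_2}, we test $\Phi$ against observables that vanish when the first particle meets another one. They commute with the interaction, and they show that the one-particle density matrix of $\Phi$ essentially stops moving for $t\gg N^2$. The phase of $v$, on the other hand, keeps rotating.

\begin{remark}[Some open problems]
We do not prove a lower bound for $\alpha_N$ when $t\le C_*N^2$, and we do not identify the limit dynamics for $t\sim N^2$. The sign $\lambda>0$ is essential in Lemma \ref{lemma_key}. It would also be interesting to find the time of validity for the repulsive Coulomb interaction in three dimensions, which is of long range as well.
\end{remark}

\subsection{Comparison with other methods}

The functional $\alpha_N$ is the one used in Pickl's counting method \cite{Pi,KP}, on which \cite{Ro} is based. There $d\alpha_N/dt$ is bounded by a counting functional times a norm of $u$. Even if this norm is $\lambda\|u(t)\|_{L^\infty}^2\sim ct^{-1}$, the outcome is a power of $t$ whose exponent grows with the data. In our argument the large constant multiplies $\cD+\kappa/t$ instead of $\alpha$, and this quantity is controlled by the almost monotone energy $\cE$.

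The term $\cP$ resembles the modulated energy of Serfaty \cite{Se}, which Golse and Paul \cite{GP} used for a joint mean-field and classical limit. The smearing of point charges goes back to Onsager \cite{On}, and the localization to small boxes is standard for the ground state energy of Bose gases \cite{LSY}. The additional requirement here is that only the kinetic energy $\kappa$ of the fluctuations may be spent. Using the full kinetic energy would produce an error that does not vanish as $N\to\infty$. The cutoff in the proof of Theorem \ref{theorem_2} is a correlation factor of Jastrow type \cite{Ja}.

\subsection{Organization of the paper}

Section \ref{section_2} collects the basic properties of $\Phi$ and $v$, and contains the identity and the lower bound for the modified energy. Theorem \ref{theorem_1} is proved in Section \ref{section_3}, and Theorem \ref{theorem_2} in Section \ref{section_4}.

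\subsection{Notation}
\begin{itemize}
\item $\<t\>=(1+t^2)^{1/2}$. A prime always denotes $\partial_x$.
\item $\<f,g\>=\int\overline fg$ is antilinear in $f$. We write $\|\cdot\|$ for the $L^2$-norm and $\|\cdot\|_\infty$ for the $L^\infty$-norm.
\item For an operator $A$ on $L^2(\R)$, $A_j$ acts on the variable $x_j$, and $[\![A]\!]=\<\Phi,A_1\Phi\>=\E\<f,Af\>$.
\item Functions in $H^1(\R)$ are identified with their continuous representatives.
\item $A\lesssim B$ means $A\le CB$, where $C$ may depend on $\lambda$ and $u_0$, but not on $N$, $t$ or $r$.
\end{itemize}

\section{Preliminaries}
\label{section_2}

\subsection{The many-body equation}

We have $\Psi_N\in C(\R;H^1(\R^N))$. For a bounded Lipschitz weight $w\ge0$ the interaction does not contribute to $\frac d{dt}\|w\Psi_N\|^2$, so $\|w\Psi_N\|$ is Lipschitz in $t$ with constant $\|\nabla w\|_\infty\sup_t\|\nabla\Psi_N\|$. Taking $w=\min\{|X|,R\}$ and $R\to\infty$ gives $|X|\Psi_N\in C(\R;L^2)$. Hence
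$$
\Phi\in C([1,\infty);H^1(\R^N))\cap C^1([1,\infty);H^{-1}(\R^N)),
$$
and \eqref{Phi} holds in $H^{-1}$. If $\mathsf B$ is a bounded self-adjoint operator on $L^2(\R^N)$ that is also bounded on $H^1(\R^N)$, then
\begin{align}
\label{Heisenberg}
\frac d{dt}\<\Phi,\mathsf B\Phi\>=-\frac2t\Im\<\Phi,S\mathsf B\Phi\>
\end{align}
in the sense of forms. Since $\Phi$ is symmetric, every bounded function $\chi$ satisfies
\begin{align}
\label{symmetry}
[\![\chi]\!]-\int\chi\rho\,dx=\E\Big[\|f\|^2\int\chi\,d\nu\Big].
\end{align}

\begin{lemma}
\label{lemma_Phi}
{\rm(1)} Let $K=\E\|f'\|^2$ and $F=\frac{K}{2t}+\frac\lambda2\E\int|f|^2d\mu$. Then $\frac{d}{dt}F=-\frac{K}{2t^2}$. In particular, $K\lesssim t$.

{\rm(2)} Let $A(t)$ be a $C^1$ family of self-adjoint operators that are bounded on $L^2(\R)$ and on $H^1(\R)$. Put $DA=\partial_tA+i[h,A]$, understood as a form on $H^1(\R)$. Then
\begin{align}
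\label{one_body}
\frac d{dt}[\![A]\!]=[\![DA]\!]-\frac{2\lambda}t\Im\E\int\overline f\,Af\,d\nu.
\end{align}
\end{lemma}

\begin{proof}
By symmetry, $NF=\<\Phi,S\Phi\>$. The operator $S(1+\ep S)^{-1}$ commutes with $S$, so
$$
\frac d{dt}\<\Phi,S(1+\ep S)^{-1}\Phi\>=\<(1+\ep S)^{-1}\Phi,(\partial_tS)(1+\ep S)^{-1}\Phi\>.
$$
We integrate in time and let $\ep\to0$, using that $(1+\ep S)^{-1}\to1$ strongly in $H^1$. This proves the identity in (1). Since $F(1)=\frac12\|v'(1)\|^2+\frac\lambda2\|\rho(1)\|^2$ does not depend on $N$, we get $K\le2tF(1)\lesssim t$.

For (2), apply \eqref{Heisenberg} to $A_1$ and add $[\![\partial_tA]\!]$. The terms of $S$ that do not involve $x_1$ commute with $A_1$ and give real numbers. The remaining terms form the operator $T/(2t)+\lambda\mu=th+\lambda\nu$ acting on $f$, which yields \eqref{one_body}.
\end{proof}

\subsection{Estimates for the NLS solution}

The solution of \eqref{NLS} belongs to $C^\infty(\R;\mathcal S(\R))$; see \cite{HNT}. We use the following form of \cite[Theorem 1.1]{DZ}.

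\begin{proposition}[Deift--Zhou]
\label{prop_DZ}
There exists a continuous function $\varphi\not\equiv0$, vanishing at infinity and with $|\varphi|^2\in H^1(\R)$, such that
\begin{align}
\label{DZ}
\big\|v(t)-\varphi\,e^{-i\lambda|\varphi|^2\log t}\big\|_\infty\to0,\quad t\to\infty.
\end{align}
\end{proposition}

In \cite{DZ} the result is stated, with an error $O(t^{-c})$ in \eqref{DZ} for every $c<1/4$, for the equation $i\partial_\tau q+q''=2|q|^2q$ with arbitrary data in $H^1\cap\<x\>^{-1}L^2$. It applies to $q(\tau,x)=\sqrt\lambda\,u(2\tau-1,x)$. The reflection coefficient $\mathsf r\not\equiv0$ lies in the same space and satisfies $\|\mathsf r\|_\infty<1$, and $\lambda|\varphi|^2=-\frac1{2\pi}\log(1-|\mathsf r|^2)$. The explicit formula for $\arg\varphi$ given there is continuous wherever $\mathsf r\ne0$. This gives the stated properties of $\varphi$.

By \eqref{DZ}, we can fix $M\ge1$ such that $\rho(t,x)\le M$ for all $t\ge1$ and $x\in\R$.

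\begin{lemma}
\label{lemma_v}
We have $\|v(t)\|_{H^4}\lesssim t^{1/16}$ for $t\ge1$, and $\displaystyle\limsup_{t\to\infty}|\<v(t),v(2t)\>|<1$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge4$. Let $a$ be a standard mollification of $v$ at the scale $\ell=t^{-1/m}$, and let $b=v-a$. The function $\varphi$ is uniformly continuous, $|\varphi|^2$ is H\"older continuous of order $1/2$, and $\ell^{1/2}\log t\to0$. Hence \eqref{DZ} implies that $\eta(t):=\|b(t)\|_\infty\to0$. For large $t$ and $1\le j\le m-1$, the Gagliardo--Nirenberg inequality gives
$$
\|\partial_x^jv\|_{L^{2m/j}}\le C_m\big(\ell^{-j}+\eta^{1-j/m}\|\partial_x^mb\|^{j/m}\big)\le C_m\big(t+\eta^{1/m}\|\partial_x^mv\|\big)^{j/m}.
$$
Now $\partial_x^m(|v|^2v)=2\rho\,\partial_x^mv+v^2\partial_x^m\overline v+R_m$, where $R_m$ contains only derivatives of order less than $m$. By H\"older's inequality, $\|R_m\|\le C_m(t+\eta^{1/m}\|\partial_x^mv\|)$. Thus, for $t$ large depending on $m$,
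$$
\frac d{dt}\|\partial_x^mv\|\le\frac{\lambda M+1}{t}\|\partial_x^mv\|+C_m.
$$
It follows that $\|\partial_x^mv\|\le C_mt^{\lambda M+1}$, with an exponent independent of $m$. Interpolating with $\|v\|=1$ and taking $m\ge64(\lambda M+1)$ proves the first claim.

Next choose a compact interval $I$ on which $|\varphi|$ is positive and not constant. By \eqref{DZ},
$$
2-2|\<v(t),v(2t)\>|=\min_{\vartheta\in\R}\|v(t)-e^{i\vartheta}v(2t)\|^2\ge\min_{\vartheta\in\R}\big\|\varphi\big(1-e^{i\vartheta-i\lambda|\varphi|^2\log2}\big)\big\|_{L^2(I)}^2-o(1).
$$
The last minimum is positive, because $|\varphi|^2$ is continuous and not constant on $I$.
\end{proof}

\subsection{Energy estimates for the fluctuations}

We use the notation \eqref{decomposition} and \eqref{energy}. Note that $\|f\|^2=|G|^2+\|\psi\|^2$.

\begin{lemma}[Modified energy identity]
\label{lemma_identity}
Let $G_1=\<v'',\psi\>$. Then, for $t\ge1$,
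\begin{align}
\label{identity_alpha}
\frac{d\alpha}{dt}&=\frac{2\lambda}t\Im\E\Big[G\int\overline\psi v\,d\nu\Big],\\
\nonumber
\frac{d\cE}{dt}&=-\frac\kappa{2t^2}+\frac\lambda{t^2}\Im\E\Big[-\int\rho'\,\overline\psi\psi'dx+\|\psi\|^2\int\overline vv''d\nu\\
\label{identity_E}
&\hspace{4.5cm}-G_1\int\overline fv\,d\nu-G\int\overline\psi v''d\nu\Big].
\end{align}
\end{lemma}

\begin{proof}
Let $p=|v\>\<v|$ and $q=1-p$. By \eqref{v} we have $Dp=0$. Since $\alpha=1-[\![p]\!]$, and since $\int\overline f\,pf\,d\nu$ differs from $G\int\overline\psi v\,d\nu$ by a real number, \eqref{one_body} gives \eqref{identity_alpha}.

The operator $B=T-qTq=pT+Tp-pTp$ has finite rank and a Schwartz kernel, and
$$
Bf=-G_1v-Gv'',\quad\kappa=K-[\![B]\!].
$$
By \eqref{symmetry}, $\cP=\E\int|f|^2d\mu-2[\![\rho]\!]+\|\rho\|^2$. Therefore
$$
\cE=F-\frac{[\![B]\!]}{2t}-\lambda[\![\rho]\!]+\frac\lambda2\|\rho\|^2,
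$$
and Lemma \ref{lemma_Phi} (1) yields
\begin{align}
\label{identity_1}
\frac{d\cE}{dt}=-\frac\kappa{2t^2}-\frac1{2t}\frac d{dt}[\![B]\!]-\lambda\frac d{dt}\Big([\![\rho]\!]-\frac12\|\rho\|^2\Big).
\end{align}
We have $DB=DT-q(DT)q$ and $\<g,(DT)g\>=-\frac{2\lambda}t\Im\int\rho'\,\overline gg'dx$. Thus \eqref{one_body} gives
\begin{align}
\label{identity_2}
-\frac1{2t}\frac d{dt}[\![B]\!]=\frac\lambda{t^2}\Im\E\Big[\int\rho'\big(\overline ff'-\overline\psi\psi'\big)dx+\int\overline f\,Bf\,d\nu\Big].
\end{align}
Using \eqref{one_body} again, together with \eqref{symmetry} and $\partial_t\rho=-t^{-2}\Im(\overline vv'')$, we get
\begin{align}
\label{identity_3}
-\lambda\frac d{dt}\Big([\![\rho]\!]-\frac12\|\rho\|^2\Big)=\frac\lambda{t^2}\Im\E\Big[-\int\rho'\,\overline ff'dx+\|f\|^2\int\overline vv''d\nu\Big].
\end{align}
Finally, $\overline f\,Bf=-G_1\overline fv-G\overline\psi v''-|G|^2\overline vv''$. Inserting \eqref{identity_2} and \eqref{identity_3} into \eqref{identity_1} proves \eqref{identity_E}.
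\end{proof}

We turn to the lower bound for $\cP$. Fix $t$ and $0<r\le1$, and divide $\R$ into the intervals $I=[a,a+r)$, $a\in r\mathbb Z$. Let $k_I$ be the Green function of $1-r^2\partial_x^2$ on $I$ with Neumann boundary conditions:
$$
k_I(x,y)=k_I(y,x)=\frac{1}{r\sinh1}\cosh\frac{x-a}r\,\cosh\frac{a+r-y}r,\quad x\le y.
$$
It satisfies
\begin{align}
\label{kernel}
\frac1{2r}\le k_I\le\frac2r,\quad\int_Ik_I(x,y)\,dy=1.
\end{align}
For a finite real measure $\omega$, put $U_\omega(x)=\int_Ik_I(x,y)d\omega(y)$ and $D_I(\omega)=\int_IU_\omega\,d\omega$. Let $\|\chi\|_I^2=\int_I(|\chi|^2+r^2|\chi'|^2)dx$. Then, for $\chi\in H^1(I)$,
\begin{align}
\label{duality}
\int_I\chi\,d\omega=\int_I\big(\chi U_\omega+r^2\chi'U_\omega'\big)dx.
\end{align}
In particular $D_I(\omega)=\|U_\omega\|_I^2$, and
\begin{align}
\label{duality_2}
\Big|\int_I\chi\,d\omega\Big|\le\|\chi\|_ID_I(\omega)^{1/2},\quad\sup_I|\chi|^2\le\frac2r\|\chi\|_I^2.
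\end{align}

Set $\Lambda=40M$. Given $Y$, we call $I$ \emph{crowded} if $\mu(I)>\Lambda r$, and \emph{regular} otherwise. By \eqref{kernel} we have $0\le U_\rho\le M$, and
\begin{align}
\label{D_bound}
D_I(\nu)\le D_I(\mu)+D_I(\rho)\le3\Lambda^2r\quad\text{if $I$ is regular.}
\end{align}
Let $\Omega=\Omega(Y)$ be the union of the crowded intervals, and define
\begin{align}
\label{D}
\mathfrak d^2=\sum_{I\text{ regular}}D_I(\nu),\quad
\cD=\E\Big[\|f\|^2\big(\mathfrak d^2+\mu(\Omega)\big)+\int_\Omega|f|^2d\mu\Big].
\end{align}

\begin{lemma}[Key lower bound]
\label{lemma_key}
Suppose that $1/N\le r\le1$ and $r\|v'\|_\infty\le1$. Let $L=\|v'\|_\infty^2+\|\rho'\|^2$ and $\ep=1/(12\Lambda^2)$. Then there exists $C_0$, depending only on $M$, such that
\begin{align}
\label{key}
\cP\ge\ep\cD-C_0r^2(\kappa+L\alpha)-\frac{C_0}{Nr}.
\end{align}
\end{lemma}

\begin{proof}
All constants in this proof depend only on $M$. For each $I$, set
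$$
R_I=\|\psi'\|_{L^2(I)}^2+\|v'\|_\infty^2\|\psi\|_{L^2(I)}^2+\|\rho'\|_{L^2(I)}^2\|\psi\|^2,
$$
so that $\E\sum_IR_I=\kappa+L\alpha$. Define
$$
\Theta_I(x,Y)=\begin{cases}
\mathbf 1_I(x)U_\nu(x)-\int_I\rho U_\nu-2\ep D_I(\nu)\big(1+r^{-1}\mathbf 1_I(x)\big),&I\text{ regular},\\[1mm]
(\Lambda/4-M)\mathbf 1_I(x)-3M\mu(I),&I\text{ crowded}.
\end{cases}
$$
The sum $\sum_I|\Theta_I|$ is bounded, which justifies the interchanges of sums and integrals below.

\emph{Step 1: regular intervals.} We claim that
\begin{align}
\label{key_1}
\int_I\sigma\,d\nu\ge\int_\R\Theta_I|f|^2dx+\ep D_I(\nu)\|f\|^2-Cr^2R_I.
\end{align}
By \eqref{duality},
$$
\int_I\sigma\,d\nu\ge\int_I\sigma U_\nu\,dx-r\|\sigma'\|_{L^2(I)}D_I(\nu)^{1/2}.
$$
Since $f=Gv+\psi$, we have
$$
\sigma'=2\Re(\overline f\psi')+2\Re(\overline\psi Gv')-\rho'\|\psi\|^2.
$$
Every term here contains $\psi$, and this is why only $\kappa$ and $\alpha$ appear in \eqref{key}. By \eqref{duality_2} and $r\|v'\|_\infty\le1$,
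$$
\sup_I|f|\le C\big(r^{-1/2}\|f\|_{L^2(I)}+\|f\|+r^{1/2}\|\psi'\|_{L^2(I)}\big).
$$
Consequently,
$$
\|\sigma'\|_{L^2(I)}\le C\big(\|f\|+r^{-1/2}\|f\|_{L^2(I)}\big)R_I^{1/2}+Cr^{1/2}R_I.
$$
Young's inequality and \eqref{D_bound} now give
$$
r\|\sigma'\|_{L^2(I)}D_I(\nu)^{1/2}\le\ep D_I(\nu)\big(\|f\|^2+r^{-1}\|f\|_{L^2(I)}^2\big)+Cr^2R_I.
$$
As $\int_I\sigma U_\nu\,dx=\int_\R|f|^2(\mathbf 1_IU_\nu-\int_I\rho U_\nu)dx$, this proves \eqref{key_1}.

\emph{Step 2: crowded intervals.} We claim that
\begin{align}
\label{key_2}
\int_I\sigma\,d\nu\ge\int_\R\Theta_I|f|^2dx+\mu(I)\|f\|^2+\frac12\int_I|f|^2d\mu-\Lambda r^2R_I.
\end{align}
Since $\rho\le M$,
$$
\int_I\sigma\,d\nu\ge\int_I|f|^2d\mu-M\|f\|_{L^2(I)}^2-M\mu(I)\|f\|^2.
$$
For $x,y\in I$ we have $|f(x)|^2\le2|f(y)|^2+2r\|f'\|_{L^2(I)}^2$. We integrate in $x$, average in $y$ with respect to $\mu$, and use $\mu(I)>\Lambda r$ to obtain
$$
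\frac\Lambda4\|f\|_{L^2(I)}^2\le\frac12\int_I|f|^2d\mu+\frac\Lambda2r^2\|f'\|_{L^2(I)}^2.
$$
The last term is at most $\Lambda r^2R_I+\Lambda r^3\|v'\|_\infty^2|G|^2\le\Lambda r^2R_I+\mu(I)\|f\|^2$. Since $M\ge1$, \eqref{key_2} follows.

\emph{Step 3: symmetrization.} Since $|\Phi|^2$ is symmetric, we may replace $\Theta_I$ in the integral $\int_{\R^N}\Theta_I|\Phi|^2$ by its average $\overline\Theta_I(X)$ over the $N$ choices of the distinguished particle. Let
$$
\hat\mu=\frac1{N-1}\sum_{j=1}^N\delta_{x_j},\quad\hat\nu=\hat\mu-\rho\,dx,\quad m=\hat\mu(I)\le2.
$$
When $x_j$ is the distinguished particle, $\nu$ becomes $\nu_j=\hat\nu-\delta_{x_j}/(N-1)$. The fraction of particles lying in $I$ is $m(N-1)/N\in[m/2,m]$. We claim that
\begin{align}
\label{key_3}
\overline\Theta_I\ge-\frac{Cm}{Nr}.
\end{align}

Suppose first that $m\le\Lambda r$. Then $I$ is regular for every $j$. By \eqref{kernel},
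$$
U_{\hat\nu}-\frac{2}{r(N-1)}\le U_{\nu_j}\le U_{\hat\nu}\le\frac{2m}r\quad\text{on }I.
$$
Hence
\begin{align*}
\frac1N\sum_{j=1}^N\Big(\mathbf 1_I(x_j)U_{\nu_j}(x_j)-\int_I\rho U_{\nu_j}\Big)
&\ge\frac{N-1}N\int_IU_{\hat\nu}\,d\hat\mu-\int_I\rho U_{\hat\nu}-\frac{2m}{Nr}\\
&\ge D_I(\hat\nu)-\frac{6m}{Nr}.
\end{align*}
Moreover, $D_I(\nu_j)\le2D_I(\hat\nu)+4\cdot\mathbf 1_I(x_j)/(r(N-1)^2)$, so
$$
\frac1N\sum_{j=1}^ND_I(\nu_j)\big(1+r^{-1}\mathbf 1_I(x_j)\big)\le2(1+\Lambda)D_I(\hat\nu)+\frac{32m}{(Nr)^2}.
$$
Since $4\ep(1+\Lambda)\le1$ and $Nr\ge1$, we obtain \eqref{key_3}.

Suppose next that $m>\Lambda r$. If the distinguished particle lies outside $I$, then $I$ is crowded and $\Theta_I=-3Mm$. If it lies in $I$, then $\Theta_I\ge\Lambda/4-4M$. Indeed, this is clear if $I$ is crowded, because $\mu(I)\le1$. If $I$ is regular, we still have $\mu(I)\ge m-2/N\ge\Lambda r/2$. Then \eqref{kernel} and \eqref{D_bound} give
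$$
U_\nu\ge\frac\Lambda4-M,\quad\int_I\rho U_\nu\le\int_IU_\rho\,d\mu\le M,\quad2\ep D_I(\nu)(1+r^{-1})\le1.
$$
Therefore $\overline\Theta_I\ge\frac m2(\Lambda/4-4M)-3Mm=0$, and \eqref{key_3} holds in this case too.

We now sum \eqref{key_1} and \eqref{key_2} over $I$ and integrate in $Y$. Since $\sum_I\hat\mu(I)\le2$, \eqref{key_3} gives \eqref{key}.
\end{proof}

\section{Proof of Theorem \ref{theorem_1}}
\label{section_3}

We first show that $\cD$ controls the integrals against $\nu$ that appear in Lemma \ref{lemma_identity}.

\begin{proposition}
\label{prop_error}
Suppose that $r\le1$ and $r\|v'\|_\infty\le1$, and put $\mathcal R=(\alpha+r^2\kappa)^{1/2}\cD^{1/2}+\cD$. Then, for $g\in W^{1,\infty}(\R)$,
\begin{align}
\label{error_1}
\E\Big[\|f\|\Big|\int\overline\psi g\,d\nu\Big|\Big]&\lesssim\big(\|g\|_\infty+r\|g'\|_\infty\big)\mathcal R,\\
\label{error_2}
\E\Big[\|\psi\|\Big|\int\overline fv\,d\nu\Big|\Big]&\lesssim\mathcal R.
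\end{align}
\end{proposition}

\begin{proof}
By \eqref{duality_2} and the Cauchy--Schwarz inequality, every $\chi\in H^1(\R)$ satisfies
\begin{align}
\label{error_3}
\Big|\int\chi\,d\nu\Big|\le\big(\|\chi\|+r\|\chi'\|\big)\mathfrak d+\int_\Omega|\chi|\,d\mu+\int_\Omega|\chi|\rho\,dx.
\end{align}
Note also that $\int_\Omega\rho\,dx\le\mu(\Omega)$, since $M\le\Lambda$.

To prove \eqref{error_1}, we may assume $\|g\|_\infty+r\|g'\|_\infty=1$, and we take $\chi=\overline\psi g$. After multiplication by $\|f\|$, the first term in \eqref{error_3} is $\lesssim(\|\psi\|+r\|\psi'\|)\|f\|\mathfrak d$. Since $|\psi|\le|f|+M^{1/2}\|f\|$, the second is
$$
\lesssim\int_\Omega|f|^2d\mu+\|f\|^2\mu(\Omega).
$$
The third is at most $\|\psi\|\|f\|(M\mu(\Omega))^{1/2}$. Integrating in $Y$ and recalling \eqref{D} gives \eqref{error_1}.

For \eqref{error_2}, write $\overline fv=\overline\psi v+\overline G\rho$. The first part is covered by \eqref{error_1}, since $\|\psi\|\le\|f\|$. For the second, we have $\|\rho\|+r\|\rho'\|\lesssim1$, so \eqref{error_3} yields
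$$
\|\psi\||G|\Big|\int\rho\,d\nu\Big|\lesssim\|\psi\|\|f\|\mathfrak d+\|f\|^2\mu(\Omega).
$$
The integral of the right-hand side in $Y$ is $\lesssim\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_1}]
Take $r=r_0t^{-1/2}$. By Lemma \ref{lemma_v}, we can fix $r_0\in(0,1]$, independent of $N$, such that $r\|v'\|_\infty\le1$ for all $t\ge1$ and $2\lambda C_0r_0^2\le1$. If $t>r_0^2N^2$, then $\alpha\le1\le t^{1/2}/(r_0N)$. We may therefore assume $1\le t\le r_0^2N^2$, so that $r\ge1/N$.

Put $Z=\kappa/t+\cD$. Since $r^2L\lesssim t^{-7/8}$, Lemma \ref{lemma_key} gives constants $C_1,C_2>0$ such that
\begin{align}
\label{proof_1}
\cE\ge\frac Z{C_1}-C_2t^{-7/8}\alpha-C_2\frac{t^{1/2}}N.
\end{align}
By \eqref{identity_alpha}, \eqref{error_1} with $g=v$, and Young's inequality,
\begin{align}
\label{proof_2}
\frac{d\alpha}{dt}\le\frac{C\mathcal R}t\le\frac\alpha{4t}+C_3\frac Zt.
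\end{align}

Next we estimate the four terms in the bracket in \eqref{identity_E}, using Lemma \ref{lemma_v}. The first is $\lesssim t^{1/16}(\alpha\kappa)^{1/2}$. The second is $\lesssim t^{1/16}\alpha$, because the total variation of $\nu$ is at most $2$. The third is $\lesssim t^{1/16}\mathcal R$ by \eqref{error_2} and $|G_1|\le\|v''\|\|\psi\|$. The fourth is $\lesssim t^{1/16}\mathcal R$ by \eqref{error_1} with $g=v''$. Hence
\begin{align}
\label{proof_3}
\frac{d\cE}{dt}\le-\frac\kappa{2t^2}+Ct^{-2+1/16}\big((\alpha\kappa)^{1/2}+\alpha+Z\big)\le Ct^{-15/8}(\alpha+Z).
\end{align}

Now let $\theta=1/(4C_1C_3)$ and define
$$
Q=\cE+\big(\theta+C_2t^{-7/8}\big)\alpha+C_2\frac{t^{1/2}}N.
$$
By \eqref{proof_1}, we have $Q\ge\theta\alpha+Z/C_1$. The function $Q$ does not involve $\cD$ and is of class $C^1$. By \eqref{proof_2} and \eqref{proof_3},
\begin{align*}
\frac{dQ}{dt}&\le\frac1{4t}\Big(\theta\alpha+\frac Z{C_1}\Big)+Ct^{-15/8}(\alpha+Z)+\frac{C_2}{2Nt^{1/2}}\\
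&\le\Big(\frac1{4t}+Ct^{-15/8}\Big)Q+\frac{C_2}{2Nt^{1/2}}.
\end{align*}
At $t=1$ we have $\psi=0$ and $\sigma=0$, so $Q(1)=C_2/N$. Gronwall's inequality gives
$$
Q(t)\lesssim\frac{t^{1/4}}N\Big(1+\int_1^ts^{-3/4}ds\Big)\lesssim\frac{t^{1/2}}N.
$$
Since $\alpha_N(t-1)=\alpha(t)\le Q(t)/\theta$, this proves \eqref{main}.

Finally, the commuting projections $p_j$ satisfy $1-p_1\cdots p_k\le\sum_{j\le k}(1-p_j)$. Hence $1-\<u^{\otimes k},\gamma_N^{(k)}u^{\otimes k}\>\le k\alpha_N$. Then \eqref{main_trace} follows from the inequality $\Tr|\gamma-|g\>\<g||\le2(1-\<g,\gamma g\>)^{1/2}$, valid for any density matrix $\gamma$ and unit vector $g$.
\end{proof}

\section{Proof of Theorem \ref{theorem_2}}
\label{section_4}

The following lemma uses nothing about $\Phi$ except \eqref{Heisenberg}, its symmetry, and the bound $K\lesssim t$.

\begin{lemma}
\label{lemma_freeze}
Let $g\in H^1(\R)$ with $\|g\|=1$, and let $P=|g\>\<g|$. Then, for $1\le t_1\le t_2$,
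$$
\big|[\![P]\!](t_2)-[\![P]\!](t_1)\big|\lesssim\|g\|_\infty\Big(\frac{N^2}{t_1}\Big)^{1/4}+\|g'\|\,t_1^{-1/2}.
$$
\end{lemma}

\begin{proof}
For $\ell>0$, let
$$
J(x,Y)=\min\Big\{1,\ \ell^{-1}\min_{j\ge2}|x-x_j|\Big\},\quad\mathsf B=JP_1J.
$$
The function $J$ is Lipschitz, so \eqref{Heisenberg} applies to $\mathsf B$. For fixed $Y$, $\mathsf B$ acts as $|Jg\>\<Jg|$. Hence
\begin{align}
\label{freeze_1}
\|\mathsf B-P_1\|_{L^2\to L^2}\le2\sup_Y\|(1-J)g\|\le2\|g\|_\infty(2N\ell)^{1/2}.
\end{align}
The interaction does not contribute to \eqref{Heisenberg}. Indeed, $\mathsf B\Phi$ vanishes on $\{x_1=x_j\}$, and the terms $\delta(x_i-x_j)$ with $i,j\ge2$ give real numbers. With $\Gamma(Y)=\<Jg,f\>$, we thus have
\begin{align}
\label{freeze_2}
\frac d{dt}\<\Phi,\mathsf B\Phi\>=-t^{-2}\sum_{j=1}^N\Im\E\<\partial_{x_j}f,\partial_{x_j}(Jg\Gamma)\>,\quad|\Gamma|\le\|f\|.
\end{align}

Since $\|J'\|^2\le2N/\ell$, the term $j=1$ in the sum is bounded by $K^{1/2}\big(\|g\|_\infty(2N/\ell)^{1/2}+\|g'\|\big)$.

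For $j\ge2$, let $V_j$ be the set of $x$ with $|x-x_j|<\ell$ whose nearest point among $x_2,\dots,x_N$ is $x_j$. Up to null sets, the $V_j$ are disjoint, $|V_j|\le2\ell$ and $|\partial_{x_j}J|\le\ell^{-1}\mathbf 1_{V_j}$. Writing $f_j=\partial_{x_j}f$ and $J_j=\partial_{x_j}J$, we have
$$
\<f_j,\partial_{x_j}(Jg\Gamma)\>=|\<Jg,f_j\>|^2+\Gamma\<f_j,J_jg\>+\<f_j,Jg\>\<J_jg,f\>.
$$
The first term is real. The sum over $j\ge2$ of the other two is bounded by
\begin{align*}
&\|g\|_\infty\Big(\frac2\ell\Big)^{1/2}\sum_{j\ge2}\big(\|f\|\|f_j\|_{L^2(V_j)}+\|f_j\|\|f\|_{L^2(V_j)}\big)\\
&\quad\le\|g\|_\infty\Big(\frac2\ell\Big)^{1/2}\|f\|\Big\{\Big(N\sum_{j\ge2}\|f_j\|_{L^2(V_j)}^2\Big)^{1/2}+\Big(\sum_{j\ge2}\|f_j\|^2\Big)^{1/2}\Big\}.
\end{align*}
By symmetry, $\E\sum_{j\ge2}\|f_j\|^2\le NK$. Exchanging $x_1$ and $x_j$, we also get
$$
\E\sum_{j\ge2}\|f_j\|_{L^2(V_j)}^2\le\int_{\R^N}|\partial_{x_1}\Phi|^2\,\#\{j\ge2\mid x_1\text{ is the nearest neighbor of }x_j\}\,dX\le2K,
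$$
because a point on the line is the nearest neighbor of at most two others.

Inserting these bounds and $K\lesssim t$ into \eqref{freeze_2} gives
$$
\Big|\frac d{dt}\<\Phi,\mathsf B\Phi\>\Big|\lesssim t^{-3/2}\big(\|g\|_\infty(N/\ell)^{1/2}+\|g'\|\big).
$$
We integrate over $[t_1,t_2]$, use \eqref{freeze_1}, and choose $\ell=t_1^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_2}]
(1) By Lemma \ref{lemma_v}, there exist $c_0>0$ and $t_0\ge1$ such that $|\<v(t),v(2t)\>|\le1-c_0$ for $t\ge t_0$. Let $P$ and $\widetilde P$ be the projections onto $v(t)$ and $v(2t)$. Lemma \ref{lemma_freeze} with $g=v(t)$, together with Lemma \ref{lemma_v}, gives
$$
[\![P]\!](2t)\ge1-\alpha(t)-C(N^2/t)^{1/4}.
$$
On the other hand, $[\![\widetilde P]\!](2t)=1-\alpha(2t)$, and the operator $P+\widetilde P$ has norm $1+|\<v(t),v(2t)\>|\le2-c_0$. Therefore
$$
\alpha(t)+\alpha(2t)\ge c_0-C(N^2/t)^{1/4}.
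$$
In the original time variable, this shows that $\alpha_N(t)+\alpha_N(2t+1)\ge c_0/2$ for $t\ge C_*N^2$, provided $C_*$ is large. The claim follows with $c_*=c_0/4$.

(2) We may assume that $\chi$ is real and $\|\chi\|_{W^{1,\infty}}=1$. By \eqref{pseudo}, it suffices to bound $\Delta(t)=[\![\chi]\!]-\int\chi\rho\,dx$ for $t\ge1$. For $t\le N^{2/3}$, Theorem \ref{theorem_1} gives
$$
|\Delta(t)|\lesssim t^{1/4}N^{-1/2}\le N^{-1/3}.
$$
By \eqref{one_body} and \eqref{v}, we have $|d\Delta/dt|\le t^{-2}(K^{1/2}+\|v'\|)\lesssim t^{-3/2}$. Hence $\Delta$ changes by at most $CN^{-1/3}$ on $[N^{2/3},\infty)$, which completes the proof.
\end{proof}

\end{document}
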